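\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem*{theoC}{Theorem C}
\newtheorem*{theoD}{Theorem D}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tr}{{\rm Tr}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[]{Decompositions of the identity and the \\ weak Banach-Mazur distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the weak Banach-Mazur distance between any two $n$-dimensional
normed spaces is at most $n^{11/16}$, up to a logarithmic factor. The previous
exponent, due to Rudelson, was $13/14$. As a consequence, the projective and the
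injective norms on the tensor product of any two such spaces differ by a factor
of at least $n^{5/16}$, up to a logarithmic factor. This improves the bound
$n^{1/6}$ of Aubrun-Lami-Palazuelos-Szarek-Winter. The main tool is a
decomposition of the identity of an arbitrary space into a Euclidean part, an
$\ell_1$ part and an $\ell_\infty$ part, at thresholds which can be prescribed.
\end{abstract}

\maketitle

\section{Introduction}

Given two $n$-dimensional real normed spaces $X$ and $Y$, how well can the
identity of $X$ be factored through $Y$? If a single factorization is required,
the best constant is the Banach-Mazur distance $d(X,Y)$. It is at most $n$ by
John's theorem, and Gluskin \cite{Gl} showed that this order is attained. One can
do better when $Y$ is the cube: the proportional Dvoretzky-Rogers factorization
and the restricted invertibility principle give $d(X,\ell_\infty^n)\le(2n)^{5/6}$
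(see \cite{Gi,Yo}), and Friedland-Naor-Youssef \cite{FNY} recently obtained
$Cn^{2/3}$.

In this paper both spaces are arbitrary, and we allow averages of factorizations.
For an operator $A$ on $X$, set
$$
q_Y(A)=\inf\Big\{\sum_i\|S_i\|\,\|T_i\| \ \Big|\ A=\sum_i S_iT_i,\quad
T_i:X\to Y,\quad S_i:Y\to X\Big\},
$$
where the sums are finite, and write $q(X,Y)=q_Y(Id_X)$. The weak Banach-Mazur
distance, introduced by Tomczak-Jaegermann \cite{TJ84}, is
$$
wd(X,Y)=\max\{q(X,Y),q(Y,X)\}.
$$
Clearly $wd(X,Y)\le d(X,Y)$, and one has $wd(\ell_1^n,\ell_2^n)=\sqrt n$. The
problem is to find how large the weak distance can be. Rudelson \cite{Ru} proved
that Gluskin's phenomenon does not survive averaging:

\begin{theoA}[Rudelson]
For any $n$-dimensional normed spaces $X$ and $Y$,
$$wd(X,Y)\le Cn^{13/14}(\log n)^{15/7}.$$
\end{theoA}

A closely related question concerns tensor norms. Denote by $\rho(X,Y)$ the
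largest ratio $\|z\|_\pi/\|z\|_\varepsilon$ between the projective and the
injective norm of a nonzero $z\in X\otimes Y$. This ratio governs the advantage of
global over local strategies for XOR games in general probabilistic theories,
which motivated the following result of \cite{ALPSW}.

\begin{theoB}[Aubrun-Lami-Palazuelos-Szarek-Winter]
For any $n$-dimensional normed spaces $X$ and $Y$, one has
$\rho(X,Y)\ge cn^{1/6}(\log n)^{-C}$.
\end{theoB}

Throughout, $n\ge3$ and $c,C$ are positive universal constants. We write
$s\lesssim t$ for $s\le C(\log n)^Ct$. Our main result improves both theorems by a
power of the dimension.

\begin{theo}\label{main}
For any $n$-dimensional normed spaces $X$ and $Y$,
$$wd(X,Y)\le Cn^{11/16}(\log n)^C.$$
Consequently, $\rho(X,Y)\ge cn^{5/16}(\log n)^{-C}$.
\end{theo}

Note that $11/16=2/3+1/48$. Thus, in the weak sense, every space does almost as
well as the cube does in the bound of \cite{FNY}. We do not determine the optimal
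exponent.

The proof shares its starting point with \cite{Ru,ALPSW}: a space is either
close enough to a Euclidean one for Gaussian operators to be efficient, or it has
a large $\ell_1$ or $\ell_\infty$ structure. The use of Chevet's inequality in this
context goes back to Benyamini-Gordon \cite{BG}, and the combination of John's
ellipsoid with the $\ell$-position to Bourgain-Milman \cite{BM}. We add two ideas.
First, we split the identity of $X$ \emph{exactly} along this alternative, at
thresholds dictated by $Y$. The splitting is the optimality condition of a
determinant maximization, in the tradition of John and Lewis \cite{Le}; a
determinant objective is also used in \cite{FNY}. Second, we exploit the failure of
random coordinate selection. If a random selection of functionals has a large norm
as an operator into $\ell_1^k$, then signed sums of $k$ of them are long, and they
can be used as new functionals.

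In Section 2, we establish two factorization lemmas. The decomposition of the
identity is proved in Section 3. In Section 4, we deduce the estimate of the weak
distance, and Section 5 contains the applications.

\section{Random factorizations}

The Euclidean norm is denoted by $|\cdot|$, and $\ell_2^n$ is identified with its
dual. The operator $z\mapsto f(z)x$ is written $f\otimes x$. The letters $g_i$ and
$\varepsilon_i$ stand for independent standard Gaussian variables and random signs.
For $u:\ell_2^n\to X$ we set $\ell(u)=(\E\|\sum g_iue_i\|^2)^{1/2}$. Recall that
$\|u\|\le\ell(u)$ and $\ell(uR)\le\ell(u)\|R\|$. We will need two classical results,
for which we refer to \cite{Pi,TJ89}.

\begin{theoC}[Figiel-Tomczak-Jaegermann, Pisier]
If $\dim X=n$ and $u:\ell_2^n\to X$, then
$$\ell(u)\le C\log n\cdot\sup\{\Tr(vu)\mid v:X\to\ell_2^n,\ \ell(v^*)\le1\}.$$
\end{theoC}

\begin{theoD}[Chevet]
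If $u:\ell_2^n\to Y$, $v:X\to\ell_2^n$ and $G$ is a standard Gaussian $n\times n$
matrix, then $(\E\|uGv\|^2)^{1/2}\le C(\|u\|\ell(v^*)+\|v\|\ell(u))$.
\end{theoD}

Observe that $q_Y$ is a norm, that $q_{Y^*}(A^*)=q_Y(A)$, and that
$q_Y(A)\le q_Z(A)\,q(Z,Y)$ for every $Z$. We will factor through $Z=\ell_1^m$. For
$1\le m\le n$ define
$$
\phi_A(m)=\frac mn\,q_{\ell_1^m}(A)\qquad\text{and}\qquad\lambda_Y(m)=q(\ell_1^m,Y),
$$
so that
\begin{equation}\label{through}
q_Y(A)\le\frac nm\,\phi_A(m)\,\lambda_Y(m).
\end{equation}

\subsection{Gaussian operators}

\begin{lem}\label{gauss}
Let $u_0:\ell_2^n\to X$, $v_0:X\to\ell_2^n$, $u:\ell_2^n\to Y$ and $v:Y\to\ell_2^n$.
Suppose that $\ell(u_0),\ell(v_0^*),\ell(u),\ell(v^*)\lesssim\sqrt n$ and
$\Tr(vu)\gtrsim n$. Then
$$q_Y(u_0v_0)\lesssim(\|v_0\|+\|u\|)(\|u_0\|+\|v\|).$$
\end{lem}

\begin{proof}
Take $T=uGv_0$ and $S=u_0G^tv$. Then $\E\,ST=\Tr(vu)\,u_0v_0$. By Theorem~D and the
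Cauchy-Schwarz inequality,
$\E\|S\|\|T\|\lesssim n(\|v_0\|+\|u\|)(\|u_0\|+\|v\|)$.
\end{proof}

\subsection{Random selection of functionals}

Let $f$ be an integrable random element of $X^*$, with independent copies $f_i$. Put
$$
D_m(f)=\E\sup_{x\in B_X}\sum_{i\le m}|f_i(x)|=\E\max_{\pm}\Big\|\sum_{i\le m}\pm f_i\Big\|.
$$
By symmetrization and the contraction principle \cite[Lemma 6.3 and Theorem 4.12]{LT},
\begin{equation}\label{GZ}
D_m(f)\le m\sup_{x\in B_X}\E|f(x)|+2\,\E\Big\|\sum_{i\le m}\varepsilon_if_i\Big\|.
\end{equation}

\begin{lem}\label{sample}
If $(f,x)$ is a random element of $X^*\times B_X$, then
$$
q_{\ell_1^m}(\E\,f\otimes x)\le\frac{D_m(f)}m\qquad\text{and}\qquad
\lambda_X(m)\le\frac{D_m(f)}{\E\|f\|}.
$$
\end{lem}

\begin{proof}
Take independent copies $(f_i,x_i)_{i\le m}$. Define $T:X\to\ell_1^m$ by
$Tz=(f_i(z))_i$, and $S:\ell_1^m\to X$ by $Se_i=x_i$. Then $\|S\|\le1$,
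$\E\|T\|=D_m(f)$ and $\E\,ST=m\,\E\,f\otimes x$, which gives the first inequality.
For the second, choose $x$ so that $f(x)=\|f\|$, and let $\Delta$ be an independent
diagonal matrix of random signs. Then $\E\,\Delta TS\Delta=\E\|f\|\cdot Id_{\ell_1^m}$.
\end{proof}

We call a random vector $\theta\in\ell_2^n$ \emph{admissible} if $|\theta|\le1$ and
$\E\,\theta\theta^t\preceq\frac1nId$. For its independent copies, the matrix Chernoff
inequality \cite[Theorem 5.1.1]{Tr} gives
\begin{equation}\label{chernoff}
\E\Big\|\sum_{i\le k}\theta_i\theta_i^t\Big\|\le\frac{2k}n+\log n\qquad(k\ge1).
\end{equation}
We write $\theta^{(k)}=k^{-1/2}\sum_{i\le k}g_i\theta_i$. This vector has the same
second moment matrix as $\theta$. Hence
\begin{equation}\label{moments}
\E|\theta^{(k)}|\le1,\qquad
\E|\langle\theta,e\rangle|\le\frac{|e|}{\sqrt n},\qquad
\E|\langle\theta^{(k)},e\rangle|\le\frac{|e|}{\sqrt n}.
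\end{equation}
For $v:X\to\ell_2^n$, define the seminorm
$$
N_k(v)=\sup\{\E\|v^*\theta^{(k)}\|\mid\theta\text{ admissible}\}.
$$
It satisfies $N_k(v)\le\|v\|$, and $N_k(Rv)\le N_k(v)$ whenever $\|R\|\le1$.

\begin{lem}\label{estimates}
Let $v:X\to\ell_2^n$ satisfy $\ell(v^*)\lesssim\sqrt n$ and $\|v\|\lesssim a$. For
every admissible $\theta$ and all $m,k\le n$,
\begin{align}
D_m(v^*\theta)&\lesssim\frac{ma}{\sqrt n}+\sqrt m\,N_m(v)\lesssim\frac{ma}{\sqrt n}+\sqrt n,
\label{single}\\
D_m(v^*\theta^{(k)})&\lesssim\frac{ma}{\sqrt n}+\sqrt m+\sqrt{\frac nk}.\label{group}
\end{align}
\end{lem}

\begin{proof}
Conditioning on the $\theta_i$ and using (\ref{chernoff}), we get for every $j\ge1$
$$
N_j(v)\le\frac{\ell(v^*)}{\sqrt j}\Big(\frac{2j}n+\log n\Big)^{1/2}\lesssim1+\sqrt{\frac nj}.
$$
Now apply (\ref{GZ}); its first term is $\lesssim ma/\sqrt n$ by (\ref{moments}). For
$f=v^*\theta$, the second term is at most $3\sqrt m\,N_m(v)$, since Rademacher averages
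are bounded by $\sqrt{\pi/2}$ times Gaussian ones. For $f=v^*\theta^{(k)}$ it is at most
$2\sqrt m\,N_{mk}(v)$, because a signed sum of $m$ independent copies of $\theta^{(k)}$
is distributed as $\sqrt m\,\theta^{(mk)}$.
\end{proof}

The following three estimates will appear repeatedly. They concern a function
$\psi$ on $\{1,\ldots,n\}$ and depend on parameters $a,s>0$ and $k\le n$:
\begin{align}
\psi(m)&\lesssim\frac m{\sqrt n}+\frac{\sqrt n}a\qquad\text{for all }m,\tag{P}\\
\psi(k)&\lesssim\frac k{\sqrt n}+\frac{s\sqrt k}a,\tag{I}\\
\psi(m)&\lesssim\frac1s\Big(\frac{ma}{\sqrt n}+\sqrt m+\sqrt{\frac nk}\Big)\qquad\text{for all }m.\tag{II}
\end{align}

\section{Decomposition of the identity}

In the next statement, a parameter equal to $\infty$ imposes no condition, and $a/s$
is read as $0$ when $s=\infty$.

\begin{theo}\label{decomposition}
Let $X$ be an $n$-dimensional normed space, $k\le n$ and $a,b,s\in[1,\infty]$. Assume
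that $s=\infty$ or $s\le a<\infty$, and that
\begin{equation}\label{compatible}
b\,\min(a,s)^2\ge n.
\end{equation}
Then $Id_X=A_0+A_1+A_2+A_3$, where:
\begin{enumerate}[\rm(i)]
\item $A_0$ is a sum of at most $C\log n$ operators $u_jv_j$, with
$u_j:\ell_2^n\to X$, $v_j:X\to\ell_2^n$ and
$$
\ell(u_j),\ell(v_j^*)\lesssim\sqrt n,\qquad\|v_j\|\le2a,\qquad\|u_j\|\le b,\qquad
\|u_j\|\|v_j\|\le C\sqrt n\Big(1+\frac as\Big).
$$
\item $A_1=0$ if $a=\infty$. Otherwise $\phi_{A_1}$ satisfies {\rm(P)}, and also {\rm(I)}
if $s<\infty$.
\item $A_2=0$ if $s=\infty$. Otherwise $\phi_{A_2}$ satisfies {\rm(II)}.
\item $A_3=0$ if $b=\infty$. Otherwise $\phi_{A_3^*}(m)\lesssim\sqrt n/b$ for
$m\le\min(n,2n/b)$.
\end{enumerate}
If $a=b=s=\infty$, then the $v_ju_j$ are orthogonal projections whose sum is the
identity of $\ell_2^n$.
\end{theo}

\begin{proof}
The proof has four steps.

\medskip
\textbf{First step: the extremal operator.} Let $\nu$ be the nuclear norm. For
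$v:X\to\ell_2^n$ define the norm
$$
h(v)=\min\{\sqrt n\,\ell(v'^*)+b\,\nu(v'')\mid v=v'+v''\},
$$
with $v''=0$ if $b=\infty$. Fix any basis of $X$ to compute determinants. Let $v$
maximize $\log|\det v|-h(v)$ under the constraints $\|v\|\le a$ and $N_k(v)\le s$. The
maximum is attained, and $v$ is invertible.

We pair $w:X\to\ell_2^n$ with $z:\ell_2^n\to X$ by $\Tr(wz)$. The gradient of
$\log|\det|$ at $v$ is then $v^{-1}$. Both constraint sets are convex and contain $0$
in their interior, so the first order condition reads
$$
v^{-1}=z_0+z_1+z_2.
$$
Here $z_0$ is a subgradient of $h$ at $v$, while $z_1$ and $z_2$ lie in the normal cones
at $v$ of the first and the second constraint. An absent constraint contributes $0$.

The function $h$ and both constraints are invariant under $v\mapsto Rv$ for $R$
orthogonal. Therefore $\Tr(Rvz_i)\le\Tr(vz_i)$ for all such $R$, which means that
$vz_i$ is symmetric positive semidefinite. These three matrices add up to the
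identity, so
\begin{equation}\label{psd}
0\preceq vz_i\preceq Id,\qquad\Tr(vz_i)\le n\qquad(i=0,1,2).
\end{equation}

\medskip
\textbf{Second step: the three multipliers.} We have $\Tr(wz_0)\le h(w)$ for all $w$,
with equality for $w=v$. By Theorem~C and by testing against operators of rank one,
\begin{equation}\label{z0}
\ell(z_0)\lesssim\sqrt n,\qquad\|z_0\|\le b.
\end{equation}
Let $v=v'+v''$ be optimal in the definition of $h(v)$. Since $h(v)=\Tr(vz_0)\le n$, we
get $\ell(v'^*)\le\sqrt n$. Moreover $\Tr(v'z_0)=\sqrt n\,\ell(v'^*)$, so $v'z_0\succeq0$
by the same invariance argument.

Suppose that $b<\infty$; then also $\Tr(v''z_0)=b\,\nu(v'')$. Write
$v''=\sum c_i\,\xi_i\otimes\theta_i$ with $c_i>0$, $\|\xi_i\|_{X^*}=|\theta_i|=1$ and
$\sum c_i=\nu(v'')$. The last equality and $\|z_0\|\le b$ force $z_0^*\xi_i=b\theta_i$.
Hence
$$
b\sum c_i\theta_i\theta_i^t=v''z_0\preceq vz_0\preceq Id.
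$$
The numbers $bc_i/n$ have sum at most $1$. Use them as probabilities, and put the
remaining mass at $0$. This gives
\begin{equation}\label{vsecond}
v''=\frac nb\,\E\,\xi\otimes\theta,\qquad\xi\in B_{X^*},\quad\theta\text{ admissible}.
\end{equation}

If $a<\infty$, then $z_1=\sum c_i\,\theta_i\otimes x_i$ with $c_i\ge0$, $x_i\in B_X$,
$|\theta_i|=1$ and $vx_i=a\theta_i$. Thus $a\sum c_i\theta_i\theta_i^t=vz_1\preceq Id$,
and in the same way
\begin{equation}\label{z1}
z_1=\frac na\,\E\,\theta\otimes x,\qquad x\in B_X,\quad\theta\text{ admissible}.
\end{equation}

Finally, let $\mathcal Z$ be the closed convex hull of all the operators
$\E\,\theta^{(k)}\otimes x$, where $\theta$ is admissible and $x\in B_X$ is random,
possibly depending on $\theta^{(k)}$. The support function of $\mathcal Z$ is $N_k$. If
$z_2\ne0$, then $N_k(v)=s$ and $z_2=tz$ with $z\in\mathcal Z$ and $\Tr(vz)=s$. By
(\ref{psd}) we have $ts\le n$, so
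\begin{equation}\label{z2}
z_2\in\frac ns\,\mathcal Z.
\end{equation}

These three representations and (\ref{moments}) yield
\begin{equation}\label{opnorms}
\|v''\|\le\frac{\sqrt n}b,\qquad\|z_1\|\le\frac{\sqrt n}a,\qquad\|z_2\|\le\frac{\sqrt n}s.
\end{equation}
By (\ref{compatible}) we have $\sqrt n/b\le\min(a,s)$. Hence $\|v'\|\le2a$ and
$N_k(v')\le2s$.

\medskip
\textbf{Third step: the $\ell_1$ and $\ell_\infty$ parts.} Set
$$
A_0=z_0v',\qquad A_1=z_1v',\qquad A_2=z_2v',\qquad A_3=v^{-1}v''.
$$
Their sum is $Id_X$. By (\ref{z1}), Lemma~\ref{sample} and (\ref{single}),
$$
\phi_{A_1}(m)\le\frac{D_m(v'^*\theta)}a\lesssim\frac m{\sqrt n}+\frac{\sqrt m\,N_m(v')}a.
$$
This gives (P) for all $m$, and (I) for $m=k$. Similarly, (\ref{z2}), Lemma~\ref{sample}
and the convexity of $q_{\ell_1^m}$ give
$\phi_{A_2}(m)\le s^{-1}\sup_\theta D_m(v'^*\theta^{(k)})$. So (II) follows from
(\ref{group}).

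For $A_3$, take $\theta$ as in (\ref{vsecond}) and apply Lemma~\ref{sample} in $X^*$:
$$
\phi_{A_3^*}(m)\le\frac{D_m(v^{-1}\theta)}b\le\frac{D_m(z_0\theta)+D_m((z_1+z_2)\theta)}b.
$$
Let $m\le\min(n,2n/b)$. By (\ref{z0}) and (\ref{single}) applied to $z_0^*$, we have
$D_m(z_0\theta)\lesssim\sqrt n$. Since
$|\sum_{i\le m}\pm\theta_i|^2\le m\|\sum_{i\le m}\theta_i\theta_i^t\|$, the estimates
(\ref{chernoff}), (\ref{opnorms}) and (\ref{compatible}) give
$$
D_m((z_1+z_2)\theta)\lesssim\frac{\sqrt{nm}}{\min(a,s)}\lesssim\sqrt n.
$$
This proves (iv).

\medskip
\textbf{Fourth step: the Euclidean part.} By John's theorem there is $J:X\to\ell_2^n$
with $\|J\|\le1$ and $\|J^{-1}\|\le\sqrt n$. Put $R=Jv^{-1}$. The bounds above show that
$\|v\|,\|v^{-1}\|\lesssim\sqrt n$. So the singular values of $R$ lie in at most
$C\log n$ intervals of the form $(t,2t]$. Let $P_j$ be the corresponding spectral
projections of $(R^tR)^{1/2}$. As $v^{-1}=J^{-1}R$ and $v=R^{-1}J$, we have
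$$
\|v^{-1}P_j\|\,\|P_jv\|\le\sqrt n\,\|RP_j\|\,\|P_jR^{-1}\|\le2\sqrt n.
$$
Define $u_j=z_0P_j$ and $v_j=P_jv'$, so that $A_0=\sum u_jv_j$. Only the bound on
$\|u_j\|\|v_j\|$ remains to be checked. Using (\ref{z0}) and (\ref{opnorms}),
\begin{align*}
\|u_j\|\|v_j\|&\le\|z_0P_j\|\,\|P_jv\|+\|z_0\|\,\|v''\|\\
&\le\|v^{-1}P_j\|\,\|P_jv\|+(\|z_1\|+\|z_2\|)\,\|v\|+\sqrt n
\le\sqrt n\Big(4+\frac as\Big).
\end{align*}
If all three parameters are infinite, then $v'=v$ and $z_0=v^{-1}$, so $v_ju_j=P_j$.
\end{proof}

The space $X$ has to be decomposed entirely. In the target space, it is enough to find
one large piece.

\begin{prop}\label{target}
Let $Y$ be an $n$-dimensional normed space. There exist $u:\ell_2^n\to Y$,
$v:Y\to\ell_2^n$ and real numbers $\alpha,\beta\le1/2$ with $\alpha+\beta\le1/2$ such that
$$
\ell(u),\ell(v^*)\lesssim\sqrt n,\qquad\Tr(vu)\gtrsim n,\qquad
\|v\|\lesssim n^\alpha,\qquad\|u\|\lesssim n^\beta.
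$$
Moreover, with $a=n^\alpha$, the function $\lambda_Y$ satisfies {\rm(P)}, and for every
choice of $k$ and $s$ it satisfies {\rm(I)} or {\rm(II)}. The same holds for
$\lambda_{Y^*}$ with $a=n^\beta$.
\end{prop}

\begin{proof}
Apply Theorem~\ref{decomposition} to $Y$ with infinite parameters. We obtain $u_0,v_0$
with $\ell(u_0),\ell(v_0^*)\lesssim\sqrt n$ and $\|u_0\|\|v_0\|\le C\sqrt n$, such that
$v_0u_0$ is the orthogonal projection onto a subspace $E$ of dimension $r\gtrsim n$. For
a nonzero subspace $F\subset E$ put $a_F=\|P_Fv_0\|$ and $b_F=\|u_0P_F\|$. Then
$1\le a_Fb_F\le C\sqrt n$.

Let $d=r/(2\log_2(C\sqrt n)+2)$ and start with $F=E$. Take a maximal orthonormal system
of vectors $e\in F$ with $\|v_0^*e\|>a_F/2$. If it has fewer than $d$ elements, replace
$F$ by the orthogonal complement of this system in $F$. This divides $a_F$ by at least
$2$ and does not increase $b_F$. Proceed in the same way with the condition
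$\|u_0e\|>b_F/2$, and repeat as long as one of the two replacements is possible. Each
replacement at least halves $a_Fb_F$. So the procedure stops after at most
$\log_2(C\sqrt n)$ steps, at a subspace $F$ of dimension at least $r/2$ in which both
systems have at least $d$ elements.

Set $u=u_0P_F$ and $v=P_Fv_0$, and define $\alpha,\beta$ by
$$
n^\alpha=\min\{\sqrt n,a_F/\sqrt C\},\qquad n^\beta=\min\{\sqrt n,b_F/\sqrt C\}.
$$
Since $a_F,b_F\lesssim\sqrt n$, all the displayed estimates of the statement hold.

Let $a=n^\alpha$. Let $\theta$ be equal to each vector of the first system with
probability $1/n$, and to $0$ otherwise. It is admissible, and
$\E\|v^*\theta\|\ge da_F/(2n)\gtrsim a$. Lemma~\ref{sample} and (\ref{single}) give (P),
and they give (I) if $N_k(v)\le s$. If $N_k(v)>s$, there is an admissible $\eta$ with
$\E\|v^*\eta^{(k)}\|>s$. Then Lemma~\ref{sample} applied to $f=v^*\eta^{(k)}$, together
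with (\ref{group}), gives (II). For $Y^*$, use $u^*$ and the second system.
\end{proof}

\section{Estimate of the weak distance}

We first record how the estimates (P), (I) and (II) combine. For $0\le p\le5/32$,
consider the two triples of parameters
$$
\begin{array}{lll}
a_+=n^{\frac12-p},\qquad&k_+=\lceil n^{\frac12-p}\rceil,\qquad&s_+=n^{\frac5{16}-\frac p2},\\[4pt]
a_-=n^{\frac3{16}+p},&k_-=\lceil n^{\frac12+p}\rceil,&s_-=n^{\frac18+\frac p2}.
\end{array}
$$
For later use, note that
\begin{equation}\label{ratios}
a_+a_-=n^{11/16},\qquad1\le\frac{a_+}{s_+}\le n^{3/16},\qquad1\le\frac{a_-}{s_-}\le n^{3/16}.
\end{equation}

\begin{lem}\label{numerics}
Let $\psi_+,\psi_-$ be nonnegative functions, whose properties refer to the triple with
the same sign. We have $\frac nm\psi_+(m)\psi_-(m)\lesssim n^{11/16}$ in each of the
following cases:
\begin{enumerate}[\rm(a)]
\item $\psi_+$ satisfies {\rm(P)}, $\psi_-$ satisfies {\rm(I)}, and $m=k_-$.
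\item $p\ge1/8$, both functions satisfy {\rm(P)}, and $m=k_-$.
\item $p\le1/12$, $\psi_+$ satisfies {\rm(P)}, $\psi_-$ satisfies {\rm(II)}, and
$m=\lceil\sqrt n\rceil$.
\item $1/12\le p\le1/8$, $\psi_+$ satisfies {\rm(I)} or {\rm(II)}, $\psi_-$ satisfies
{\rm(II)}, and $m=k_+$.
\end{enumerate}
\end{lem}

\begin{proof}
We compare exponents of $n$. In (a), (b) and (c) we have $\psi_+(m)\lesssim n^p$. The
exponent of $\psi_-(k_-)$ is at most $\max(p,\frac3{16})$ in (a) and
$\max(p,\frac5{16}-p)$ in (b). Both are at most $\frac3{16}$, so the total is at most
$(\frac12-p)+p+\frac3{16}=\frac{11}{16}$.

Under (II), the exponent of $\psi_-(\lceil n^\mu\rceil)$ is at most
$$
\max\Big(\mu+p-\frac5{16},\ \frac\mu2,\ \frac14-\frac p2\Big)-\frac18-\frac p2.
$$
In (c) this equals $\max(\frac1{16}+\frac p2,\frac18-\frac p2)$. The total is then at most
$\frac12+\max(\frac1{16}+\frac{3p}2,\frac18+\frac p2)\le\frac{11}{16}$.

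In (d) it equals $\frac18-p$. The exponent of $\psi_+(k_+)$ is at most $\frac1{16}$ under
(I), and at most $\max(\frac3{16}-\frac{3p}2,p-\frac1{16})\le\frac1{16}$ under (II). The
total is at most $(\frac12+p)+\frac1{16}+(\frac18-p)=\frac{11}{16}$.
\end{proof}

\begin{proof}[Proof of the first assertion of Theorem~\ref{main}]
It suffices to prove that $q(X,Y)\lesssim n^{11/16}$. Take $u,v,\alpha,\beta$ from
Proposition~\ref{target}. Since $q(X,Y)=q(X^*,Y^*)$ and the proposition is self-dual, we
may assume that $\alpha\ge\beta$. In particular $\beta\le1/4$. We apply
Theorem~\ref{decomposition} to $X$ with
$$
a=\begin{cases}n^{\frac{11}{16}-\alpha}&\text{if }\alpha>\frac3{16},\\ \infty&\text{otherwise,}\end{cases}
\qquad
b=\begin{cases}n^{\frac{11}{16}-\beta}&\text{if }\beta>\frac3{16},\\ \infty&\text{otherwise.}\end{cases}
$$

\medskip
\textbf{First step: the choice of $k$ and $s$.} We choose them so that
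\begin{equation}\label{A12}
q_Y(A_1)+q_Y(A_2)\lesssim n^{11/16}.
\end{equation}
In each case this will follow from (\ref{through}) and Lemma~\ref{numerics}. When
$s=\infty$, the value of $k$ plays no role and $A_2=0$. If $\alpha\le3/16$, we take
$s=\infty$, and $A_1=0$ as well.

Suppose that $3/16<\alpha\le11/32$ and put $p=\alpha-3/16$. Then $n^\alpha=a_-$ and
$a=a_+$. The function $\lambda_Y$ plays the role of $\psi_-$; it satisfies (P), and one
of (I) and (II).
\begin{itemize}
\item If $\lambda_Y$ satisfies (I), or if $p\notin(1/12,1/8)$, take $s=\infty$. As
$\phi_{A_1}$ satisfies (P), one of the cases (a), (b), (c) applies.
\item Otherwise take $(k,s)=(k_+,s_+)$. Case (d) applies to both $\phi_{A_1}$ and
$\phi_{A_2}$.
\end{itemize}

Suppose that $\alpha>11/32$ and put $p=1/2-\alpha$. Now $n^\alpha=a_+$ and $a=a_-$, and
$\lambda_Y$ plays the role of $\psi_+$.
\begin{itemize}
\item If $p\ge1/8$, take $s=\infty$. Case (b) applies to $\phi_{A_1}$.
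\item Otherwise take $(k,s)=(k_-,s_-)$. Case (a) applies to $\phi_{A_1}$, and case (c) or
(d) applies to $\phi_{A_2}$.
\end{itemize}

We must also verify (\ref{compatible}) when $b<\infty$. In that case
$3/16<\beta\le\alpha<5/16$, so $p=\alpha-3/16$, $a=a_+$ and $\min(a,s)\ge s_+$. Since
$\beta\le1/2-\alpha$, we have $b\ge n^{3/8+p}$. Therefore $bs_+^2\ge n$, as required.

\medskip
\textbf{Second step: the $\ell_\infty$ part.} Suppose that $b<\infty$ and put
$p'=\beta-3/16\le1/16$. Then $b=n^{1/2-p'}$. We use Lemma~\ref{numerics} with $p'$ in place
of $p$, with $\psi_+=\phi_{A_3^*}$ and $\psi_-=\lambda_{Y^*}$. Case (a) or (c) applies.
Indeed, these cases use (P) for $\psi_+$ only at $m=\lceil n^{1/2+p'}\rceil$ or
$m=\lceil\sqrt n\rceil$. Both values are at most $2n/b$, so the estimate is provided by
part (iv) of Theorem~\ref{decomposition}. Hence
\begin{equation}\label{A3}
q_Y(A_3)=q_{Y^*}(A_3^*)\lesssim n^{11/16}.
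\end{equation}

\medskip
\textbf{Third step: the Euclidean part.} By Lemma~\ref{gauss},
$$
q_Y(u_jv_j)\lesssim n^\alpha\|v_j\|+n^\beta\|u_j\|+n^{\alpha+\beta}+\|u_j\|\|v_j\|.
$$
We have $\|v_j\|\lesssim\min(a,\sqrt n)$ and $\|u_j\|\lesssim\min(b,\sqrt n)$. By the choice
of $a$ and $b$, the first two terms are $\lesssim n^{11/16}$. The third is at most
$\sqrt n$. The last is at most $C\sqrt n(1+a/s)\lesssim n^{11/16}$ by (\ref{ratios}).
Summing over $j$ gives $q_Y(A_0)\lesssim n^{11/16}$. Together with (\ref{A12}) and
(\ref{A3}), this finishes the proof.
\end{proof}

\section{Tensor norms and complemented subspaces}

The second assertion of Theorem~\ref{main} follows from the first by the usual trace
duality.

\begin{proof}[Proof of the second assertion of Theorem~\ref{main}]
Identify $X\otimes Y$ with the operators from $X^*$ to $Y$. The injective norm becomes the
operator norm, and the projective norm becomes the nuclear norm $\nu$. If
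$Id_{X^*}=\sum S_iT_i$ with $T_i:X^*\to Y$ and $S_i:Y\to X^*$, then
$$
n=\sum_i\Tr(S_iT_i)\le\sum_i\|S_i\|\,\nu(T_i)\le\rho(X,Y)\sum_i\|S_i\|\,\|T_i\|.
$$
Thus $\rho(X,Y)\ge n/q(X^*,Y)\gtrsim n^{5/16}$.
\end{proof}

The theorem can also be stated with a single factorization, through a sum of copies of
$Y$.

\begin{coro}
Let $X$ and $Y$ be $n$-dimensional normed spaces. There is an integer $N$ such that, for
every $1\le p\le\infty$, one can find $T:X\to\ell_p^N(Y)$ and $S:\ell_p^N(Y)\to X$ with
$ST=Id_X$ and
$$\|S\|\,\|T\|\le Cn^{11/16}(\log n)^C.$$
\end{coro}

\begin{proof}
Write $Id_X=\sum_{i\le N}t_iS_iT_i$ with $\|S_i\|=\|T_i\|=1$, $t_i>0$ and
$\sum t_i\lesssim n^{11/16}$. Define $Tx=(t_i^{1/p}T_ix)_{i\le N}$ and
$S(y_1,\ldots,y_N)=\sum t_i^{1-1/p}S_iy_i$. Then $ST=Id_X$, and H\"older's inequality gives
$\|S\|\|T\|\le\sum t_i$.
\end{proof}

By Gluskin's theorem, no bound of order smaller than $n$ is possible here with $N=1$.

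\begin{thebibliography}{99}

\bibitem{ALPSW} G.~Aubrun, L.~Lami, C.~Palazuelos, S.~J. Szarek, and A.~Winter.
Universal gaps for XOR games from estimates on tensor norm ratios.
{\em Comm. Math. Phys.}, 375:679--724, 2020.

\bibitem{BG} Y.~Benyamini and Y.~Gordon.
Random factorization of operators between Banach spaces.
{\em J. Analyse Math.}, 39:45--74, 1981.

\bibitem{BM} J.~Bourgain and V.~D. Milman.
Distances between normed spaces, their subspaces and quotient spaces.
{\em Integral Equations Operator Theory}, 9:31--46, 1986.

\bibitem{FNY} O.~Friedland, A.~Naor, and P.~Youssef.
On the Banach--Mazur radius of $\ell_\infty^n$. arXiv:2608.21112, 2026.

\bibitem{Gi} A.~A. Giannopoulos.
A note on the Banach-Mazur distance to the cube.
In {\em Geometric aspects of functional analysis}, Oper. Theory Adv. Appl. 77, pages
67--73. Birkh\"auser, 1995.

\bibitem{Gl} E.~D. Gluskin.
The diameter of the Minkowski compactum is roughly equal to $n$.
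{\em Funktsional. Anal. i Prilozhen.}, 15(1):72--73, 1981.

\bibitem{LT} M.~Ledoux and M.~Talagrand.
{\em Probability in Banach spaces}. Springer, 1991.

\bibitem{Le} D.~R. Lewis.
Ellipsoids defined by Banach ideal norms. {\em Mathematika}, 26:18--29, 1979.

\bibitem{Pi} G.~Pisier.
{\em The volume of convex bodies and Banach space geometry}. Cambridge University Press, 1989.

\bibitem{Ru} M.~Rudelson.
Estimates of the weak distance between finite-dimensional Banach spaces.
{\em Israel J. Math.}, 89:189--204, 1995.

\bibitem{TJ84} N.~Tomczak-Jaegermann.
The weak distance between finite-dimensional Banach spaces.
{\em Math. Nachr.}, 119:291--307, 1984.

\bibitem{TJ89} N.~Tomczak-Jaegermann.
{\em Banach-Mazur distances and finite-dimensional operator ideals}. Longman, 1989.

\bibitem{Tr} J.~A. Tropp.
An introduction to matrix concentration inequalities.
{\em Found. Trends Mach. Learn.}, 8:1--230, 2015.

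\bibitem{Yo} P.~Youssef.
Restricted invertibility and the Banach-Mazur distance to the cube.
{\em Mathematika}, 60:201--218, 2014.

\end{thebibliography}

\end{document}
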